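\documentclass[11pt]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Flip}{Flip}

\title{Generating Space-Optimal Quasi-Gray Codes For Several Counters:\\
Four Are Easier Than Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $k$ counters of $n$ bits each, stored together in exactly $kn$ bits.
We ask how many bits must be read, in the worst case, to increment one of them.
For a single counter, Raskin showed that the answer is $\Theta(n)$. We find the
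answer for every $k$. It is $\Theta(n)$ for $k=1,2,3$, and it is
$\Theta(\log n)$ for every $k\ge4$. In the second case, each increment or
decrement also writes only a constant number of bits. So four counters admit a
quasi-Gray code with logarithmic reads that uses every bit string, although none
of the four admits one alone.

The threshold comes from the stable homotopy groups of spheres. The obstruction
for $k$ counters is the power $\eta^k$ of the Hopf element, which is non-zero
exactly when $k\le3$. Our lower bound extends the parity argument for one
counter to these higher invariants. Our upper bound rests on a
higher-dimensional form of Barrington's commutator construction.
\end{abstract}

\chapter{Introduction}

\section{Problem Statement}

We wish to keep several counters in one bit string, with no bit to spare, and to
update any one of them after looking at very few bits. Let $d_1,\dots,d_k$ be
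positive integers, the \emph{lengths} of the counters, and call
$d=d_1+\dots+d_k$ the \emph{dimension}. A \emph{space-optimal code} for these
counters is a bijection
\[
 \Enc\colon \Z/2^{d_1}\times\dots\times\Z/2^{d_k}\longrightarrow\{0,1\}^d .
\]
The code must support two operations for each counter $i$:
\begin{itemize}
 \item $\mathit{next}_i$ adds one to counter $i$, leaving the other values as
 they are;
 \item $\mathit{previous}_i$ subtracts one from counter $i$.
\end{itemize}
Operations may arrive in any order, and nothing but the bit string is remembered
between them. We write $f_i$ for the permutation of $\{0,1\}^d$ performed by
$\mathit{next}_i$. These permutations commute.

Each operation is carried out by a Decision Assignment Tree (DAT)
\cite{Fredman}, and we count the bits that it reads and writes in the worst
case. The code is a \emph{Gray code} if every operation writes one bit, and a
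\emph{quasi-Gray code} if every operation writes a constant number of bits. Let
$R_k(n)$ be the least $r$ for which $k$ counters of length $n$ have a
space-optimal code whose $k$ increments each read at most $r$ bits.

The case $k=1$ is the subject of Jansens' thesis \cite{Jansens}. It presents
space-optimal codes that read every bit in the worst case, and codes with
logarithmic reads that skip a small fraction of the strings. It asks whether the
two advantages can be had together. Raskin \cite{Raskin} proved that for one
counter they cannot. One might expect several counters to be at least as hard as
one. We show that, up to constant factors, this is true of two and three
counters, and that it is false from four counters on.

\section{Definitions}

Logarithms have base $2$, and $[k]=\{1,\dots,k\}$. We write $\Sigma_N$ and
$\Alt_N$ for the symmetric and alternating groups.

Our spaces are simplicial sets, which we identify with their realizations when
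speaking of homotopy. A space is \emph{acyclic} if it has the integral homology
of a point. A pair $(X,Y)$ of connected spaces is \emph{$r$-connected} if
$\pi_j(X,Y)$ is trivial for $1\le j\le r$.

A $j$-simplex of the nerve $BG$ of a group $G$ is a tuple $(g_0,\dots,g_j)$ of
elements of $G$, taken up to simultaneous right multiplication. The edge
$(g_0,g_1)$ has the label $g_1g_0^{-1}$. A simplicial map $X\to BG$ thus labels
the edges of $X$ by group elements, and the product of the labels along a path
depends only on the homotopy class of the path with its ends fixed.

The \emph{torus} is $T^k=(\Delta^1/\partial\Delta^1)^k$. For $I\subseteq[k]$,
the subtorus $T^I$ consists of the points whose coordinates outside $I$ are at
the base point.

\section{Results Summary}

Our main result is that
\[
 R_k(n)=\begin{cases}
  \Theta(n)      & \text{if } k=1,2,3,\\
  \Theta(\log n) & \text{if } k\ge4,
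 \end{cases}
\]
where the implied constants do not depend on $k$. Table~\ref{table:results}
compares this with earlier work.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}\hline
Counters & Space Efficiency & Bits Read & Bits Written & Reference\\ \hline
$1$ & $1$ & $n$ & $1$ & \cite{Gray}\\
$1$ & $1$ & $n-1$ & $3$ & \cite{BGPS}\\
$1$ & $1$ & at least $n/2$ & any & \cite{Raskin}\\
$1$ & $1/2$ & $\log n+4$ & $4$ & \cite{RM}\\
$1$ & $1-o(1)$ & $O(\log n)$ & $3$ & \cite{Jansens,Bose}\\
$1$ & $1-20n/2^n$ & $\log n+6$ & $2$ & \cite{CDKS}\\ \hline
$2$ or $3$ & $1$ & $\Omega(n)$ & any & Theorem~\ref{thm:lower}\\
$4$ or more & $1$ & $O(\log n)$ & $O(1)$ & Theorem~\ref{thm:upper}\\
any & $1$ & at least $\log(n+1)$ & any & Lemma~\ref{lem:basic}\\
any & $1$ & at least $n/2$ & $1$ & Lemma~\ref{lem:gray}\\ \hline
\end{tabular}
\caption{Worst-case bounds, with $n$ bits of storage per counter. Space
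efficiency is the fraction of all bit strings that the code uses.}
\label{table:results}
\end{table}

In Section~\ref{sec:bound} we prove that two or three counters need $\Omega(d)$
reads, whatever their lengths. Raskin's argument gives nothing here, since it
applies to odd permutations and every $f_i$ is even once $k\ge2$. We know of no
earlier bound for this case beyond the logarithmic one.

In Section~\ref{sec:torusincrement} we give the \texttt{TorusIncrement}
algorithm. For four or more counters, it reads $O(\log n)$ bits and writes
$O(1)$ bits to increment or decrement. The best bound that we can obtain from
earlier publications is $n-1$, by storing the counters separately. The counters
need not have equal lengths. In particular, one counter of length $n$ can be
updated with logarithmic reads if it is stored with three companions of length
$O(\log n)$.

The main tool for this algorithm is proved in Section~\ref{sec:assembling}. If
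$A$ is an acyclic space, then the decision trees of height $r$ with values in
$A$ form an $r$-connected subspace of the space of all functions from the cube
to $A$. The number of variables plays no role. For $r=1$ this is the commutator
trick of Barrington \cite{Barrington}.

The constants in both bounds come from existence arguments in homotopy theory,
and we have not computed them. We do not improve the bounds for a single
counter.

\section{Organization of the paper}

Chapter~\ref{ch:previous} reviews earlier work and states the results from
topology that we use. Chapter~\ref{ch:dats} describes the DAT model, proves the
connectivity theorem, and computes the obstruction $\eta^k$.
Chapter~\ref{ch:lower} contains the lower bound and Chapter~\ref{ch:upper} the
upper bound; they can be read independently. Chapter~\ref{ch:conclusion} closes
with open problems.

\chapter{Previous work}\label{ch:previous}

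\section{Gray codes and quasi-Gray codes}

The Binary Reflected Gray Code (BRGC) \cite{Gray} cycles through all strings of
a given dimension and changes one bit at each step. Fredman \cite{Fredman}
introduced DATs in order to measure the cost of finding that bit, and showed
that extra storage can make the cost logarithmic.

Later work reduced the extra storage. The lazy counter of Frandsen, Miltersen
and Skyum \cite{FMS} spreads a carry over many steps and needs $\log n$ extra
bits. Rahman and Munro \cite{RM} need only one. Jansens \cite{Jansens} and Bose
\textit{et al.} \cite{Bose} brought the space efficiency arbitrarily close to
$1$. Amarilli \textit{et al.} \cite{Amarilli} recently generated all strings
with constant delay on a tape machine, whose head position would count as extra
storage in our model.

The closest construction to ours is that of Chakraborty, Das, Kouck\'y and
Saurabh \cite{CDKS}. They write a permutation as a short product of local
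operations, and step through the product using a small Gray code as a clock.
This gives binary codes that miss at most $20n$ strings, and space-optimal codes
with logarithmic reads over alphabets of odd size. We borrow their clock. The
new difficulty is that we have $k$ clocks, which may be advanced in any order,
and all orders must produce the same string.

\section{Upper and lower bounds}

For one space-optimal binary counter, Brodal, Greve, Pandey and Satti
\cite{BGPS} showed that $n-1$ reads are enough. Raskin \cite{Raskin} showed that
$n/2$ are needed. A cycle of length $2^n$ is an odd permutation, while the
inversions of a shallow DAT can be paired off using bits that it does not read.
Our Lemma~\ref{lem:even} is this pairing applied to larger configurations. We
turn it into a lower bound using a splitting by subsets that goes back to
Nakaoka \cite{Nakaoka} and Dold \cite{Dold}.

Our upper bound also draws on reversible computation. Barrington
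\cite{Barrington} computes conjunctions by commutators in a perfect group, and
Barenco \textit{et al.} \cite{Barenco} compute them with a borrowed bit whose
value is unknown. In a different setting, Ji and Yang \cite{JiYang} use the plus
construction to obtain obstructions for group actions by quantum cellular
automata. We are not aware of an earlier use of stable homotopy groups to bound
bit probes.

\section{Results from homotopy theory}

Let $Q$ be the base-point component of $\Omega^\infty S^\infty$. For $j\ge1$,
its homotopy group $\pi_j(Q)$ is the stable homotopy group of spheres $\pi_j^s$.
Let $\pi^0(X)$ be the stable cohomotopy ring of a finite connected complex $X$.
As a group it is $\Z\oplus[X,Q]$.

\begin{fact}[see \cite{Toda}]\label{fact:eta}
The groups $\pi_j^s$ are finite for $j\ge1$. The generator $\eta$ of
$\pi_1^s=\Z/2$ satisfies $\eta^3\ne0$ and $\eta^4=0$.
\end{fact}

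\begin{fact}[Barratt--Priddy--Quillen \cite{BP,Segal,Adams}]\label{fact:bpq}
There is a map $\beta\colon B\Sigma_\infty\to Q$ that induces an equivalence
from the plus construction $B\Sigma_\infty^+$ to $Q$. For an $N$-sheeted
covering $p$ of $X$, let $[p]\in\pi^0(X)$ be $N$ plus the class of
$X\to B\Sigma_N\to B\Sigma_\infty\to Q$. Then the class of a fibre product of
coverings is the product of their classes.
\end{fact}

\begin{fact}[Nakaoka \cite{Nakaoka}]\label{fact:nakaoka}
$H^q(B\Sigma_m,B\Sigma_{m-1};\F)=0$ whenever $m>2q$.
\end{fact}

\begin{fact}[\cite{HH,Hausmann,Palmer}]\label{fact:plus}
For $N\ge5$, the space $B\Alt_N^+$ is simply connected and the homotopy fibre of
$B\Alt_N\to B\Alt_N^+$ is acyclic. For fixed $j$ and all large $N$, the map
$B\Alt_N^+\to Q$ induced by $\beta$ is injective on $\pi_j$.
\end{fact}

The last statement follows from homological stability for alternating groups
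\cite[Corollary~A]{Palmer} and Whitehead's theorem, because $B\Alt_\infty^+$ is
the universal cover of $Q$.

\begin{fact}[Kan \cite{Kan}; see \cite{GJ}]\label{fact:ex}
The subdivision functor $\sd$ on simplicial sets has a right adjoint $\Ex$.
There are natural weak equivalences
$X\subseteq\Ex X\subseteq\Ex^2X\subseteq\cdots$, and the union $\Ex^\infty X$ is
a Kan complex. If $K$ is an ordered simplicial complex, then $\sd K$ is its
barycentric subdivision, and a map $K\to\Ex^tX$ represents the same based
homotopy class as its adjoint $\sd^tK\to X$.
\end{fact}

We also use obstruction theory and the relative Hurewicz theorem
\cite{Hatcher}, and minimal Kan complexes and simplicial Postnikov towers
\cite{May}.

\chapter{Decision Assignment Trees}\label{ch:dats}

\section{The Decision Assignment Tree Model}

A DAT is a binary tree. Each internal node reads one position of the string and
passes control to one of its children according to the value found. Each leaf
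assigns constants to some positions. The height of the tree is the worst-case
number of bits read.

\begin{lemma}\label{lem:basic}
A DAT that computes a permutation writes only positions that it has read on the
way to the leaf. In a space-optimal code, a DAT for $f_i$ has height at least
$\log(d_i+1)$.
\end{lemma}

\begin{proof}
If a leaf assigned an unread position, then two inputs differing only there
would have the same image. It follows that a tree of height $r$ can change at
most $2^r-1$ different positions in all. A cycle of $f_i$ contains $2^{d_i}$
strings, so $2^r-1\ge d_i$.
\end{proof}

The next lemma explains why our algorithm must write more than one bit.

\begin{lemma}\label{lem:gray}
In a space-optimal Gray code for any number of counters, a DAT for $f_i$ has
height at least $d_i/2$.
\end{lemma}

\begin{proof}
For $i\ne j$, the strings $x$, $f_ix$, $f_jf_ix$, $f_jx$ are distinct and form a
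$4$-cycle in the hypercube. Opposite edges of such a cycle flip the same
position. Hence the position flipped by $f_i$ depends only on the value of
counter $i$. Let $P_i$ be the set of positions that $f_i$ ever flips. These sets
are disjoint, since otherwise $f_ix=f_jx$ for some $x$. Also $|P_i|\ge d_i$, and
so $|P_i|=d_i$. Fixing the bits outside $P_i$ leaves a space-optimal code for
one counter of length $d_i$, and Raskin's bound applies.
\end{proof}

\section{Assembling decision trees}\label{sec:assembling}

Let $A$ be a simplicial set, and let $V$ be a finite, linearly ordered set of
Boolean variables. Define $E(V,A)$ to be the product of one copy of $A$ for each
assignment to $V$. A $j$-simplex of $E(V,A)$ is then a function from $\{0,1\}^V$
to the $j$-simplices of $A$.

A decision tree is \emph{ordered} if it reads variables in strictly increasing
order along every path. Let $Y^r(V,A)$ consist of the simplices of $E(V,A)$
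that, as functions, are computed by ordered trees of height at most $r$. This is
a subcomplex, since faces and degeneracies can be applied at the leaves.

\begin{thm}\label{thm:connected}
Let $A$ be acyclic. For every $V$ and every $r\ge0$, the space $Y^r(V,A)$ is
acyclic, and the pair $(E(V,A),Y^r(V,A))$ is $r$-connected.
\end{thm}

\begin{proof}
We use induction on $|V|$, for all $r$ at once. Every $E(V,A)$ is acyclic by the
K\"unneth formula. If $V$ is empty or $r=0$, then $Y^r(V,A)$ is the diagonal
copy of $A$, and the claims hold.

Otherwise, let $V'$ be $V$ without its first variable, and put
\[
 E=E(V',A),\qquad X=Y^{r-1}(V',A),\qquad Y=Y^r(V',A),\qquad Y'=Y^r(V,A).
\]
The two values of the first variable identify $E(V,A)$ with $E\times E$. An
ordered tree either reads this variable at its root or never reads it. So, with
$\Delta$ denoting the diagonal,
\begin{equation}\label{eq:pushout}
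 Y'=(X\times X)\cup\Delta Y,\qquad (X\times X)\cap\Delta Y=\Delta X .
\end{equation}
The Mayer--Vietoris sequence shows that $Y'$ is acyclic.

\textbf{Case $r=1$:} We must show that $\pi_1(Y')\to\pi_1(E)\times\pi_1(E)$ is
onto. The group $\pi=\pi_1(A)$ is perfect, and $\Gamma=\pi_1(E)$ is the group of
functions $\{0,1\}^{V'}\to\pi$. The image contains $(g,1)$ for each constant
function $g$. By induction, it contains $(\gamma,\gamma)$ for each
$\gamma\in\Gamma$. It therefore contains their commutator $([g,\gamma],1)$.
Taking $\gamma$ to be trivial except at one assignment, and using that $\pi$ is
perfect, we obtain all of $\Gamma\times1$. Together with the diagonal, this
generates $\Gamma\times\Gamma$.

\textbf{Case $r\ge2$:} By induction, $(E,X)$ is $(r-1)$-connected and $(E,Y)$ is
$r$-connected. The exact sequence of the triple shows that $(Y,X)$ is
$(r-1)$-connected. Up to homotopy, then, $Y$ is obtained from $X$ by attaching
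cells of dimension at least $r$. By \eqref{eq:pushout} the same is true of $Y'$
and $X\times X$, so $(Y',X\times X)$ is $(r-1)$-connected.

Put $P=\pi_r(E,X)$ and $P'=\pi_r(E\times E,Y')$. The exact sequence of the
triple $(E\times E,Y',X\times X)$ now shows that $(E\times E,Y')$ is
$(r-1)$-connected, and that the homomorphism
\[
 \theta\colon P\times P=\pi_r(E\times E,X\times X)\longrightarrow P'
\]
is onto. The diagonal map of pairs $(E,X)\to(E\times E,Y')$ factors through
$(E,Y)$, and $\pi_r(E,Y)$ is trivial. Hence $\theta(a,a)=1$ for every $a\in P$,
which gives
\[
 P'=\theta(P\times1)=\theta(1\times P).
\]
The subgroup $1\times\pi_1(X)$ of $\pi_1(X\times X)$ acts trivially on
$P\times1$, and $\pi_1(X)\times1$ acts trivially on $1\times P$. Both therefore
act trivially on $P'$. Since $\pi_1(X\times X)\to\pi_1(Y')$ is onto, all of
$\pi_1(Y')$ acts trivially on $P'$.

By the relative Hurewicz theorem \cite[Theorem~4.37]{Hatcher}, the quotient of
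$P'$ by this action is $H_r(E\times E,Y')$. That group is zero because both
spaces are acyclic. Thus $P'$ is trivial, as required.
\end{proof}

\section{The obstruction}

Commuting permutations $f_1,\dots,f_k$ of an $N$-element set define a map
$T^k\to B\Sigma_N$, and so a covering of $T^k$, in which $f_i$ labels the $i$-th
circle. The torus splits stably into spheres, which gives
\[
 \pi^0(T^k)=\bigoplus_{I\subseteq[k]}\pi^s_{|I|}\,\varepsilon_I,
 \qquad \varepsilon_I=\prod_{i\in I}\varepsilon_i .
\]
Here $\pi_0^s=\Z$, and $\varepsilon_i$ is pulled back from the generator of
$\pi^1(S^1)$ along the $i$-th projection. Up to sign, the top summand
$\pi_k^s\varepsilon_{[k]}$ is the pullback of $\pi_k(Q)$ along the map
$T^k\to S^k$ that collapses the proper subtori.

\begin{lemma}\label{lem:class}
Let $F$ be a finite non-empty set, and let $d_1,\dots,d_k\ge1$. Let $f_i$ add
one to the $i$-th cyclic factor of $F\times\prod_i\Z/2^{d_i}$. Then the class of
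$T^k\to B\Sigma_\infty\to Q$ is $|F|\,\eta^k\varepsilon_{[k]}$.
\end{lemma}

\begin{proof}
The map $\pi_1(B\Sigma_\infty)\to\pi_1(Q)=\Z/2$ is the sign, and a cycle of even
length is odd. So the $i$-th cyclic factor has class
$2^{d_i}+\eta\varepsilon_i$. By Fact~\ref{fact:bpq}, the whole covering has
class
\[
 |F|\prod_{i=1}^k\bigl(2^{d_i}+\eta\varepsilon_i\bigr)
 =|F|\,2^d+|F|\,\eta^k\varepsilon_{[k]} ,
\]
because each mixed term is a multiple of $2\eta=0$. It remains to subtract the
number of sheets.
\end{proof}

Changing the encoding only conjugates the permutations, so every space-optimal
code for $k$ counters has the class $\eta^k\varepsilon_{[k]}$.

\chapter{A linear lower bound for at most three counters}\label{ch:lower}

The sign of a permutation is determined by its number of inversions modulo $2$.
We show that, in the same way, the class $\eta^k\varepsilon_{[k]}$ is detected
by counting configurations of bounded size modulo $2$. We then show that shallow
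DATs make all of these counts even.

\section{Counting patterns}

A \emph{$j$-structure} is a finite set with $j+1$ linear orders
$<_0,\dots,<_j$, taken up to isomorphism. The simplex $(g_0,\dots,g_j)$ of
$B\Sigma_N$ gives a structure on $[N]$, in which $x<_ax'$ means
$g_a(x)<g_a(x')$. This is a bijection between the $j$-simplices of $B\Sigma_N$
and the $j$-structures of size $N$. A face map forgets an order, and a
degeneracy repeats one.

The inclusion $B\Sigma_N\subseteq B\Sigma_{N+1}$ adds a point that is last in
every order. Call a structure a \emph{pattern} if it has no such point. The
simplices of $B\Sigma_\infty$ correspond to the patterns. Those of size $m$ are
the simplices of $B\Sigma_m$ that do not lie in $B\Sigma_{m-1}$, and the empty
pattern is the base point.

For a $j$-pattern $p$ and a $j$-structure $\sigma$, let $\nu_p(\sigma)\in\F$ be
the parity of the number of subsets of $\sigma$ that induce $p$. Adding a common
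last point to $\sigma$ creates no new copy of $p$, so $\nu_p$ is a function on
the $j$-simplices of $B\Sigma_\infty$. For example, the only $1$-pattern of size
two is an inversion, and its count is the sign.

We have $\nu_p(p)=1$, and $\nu_p(\sigma)=0$ for every other pattern $\sigma$
with $|\sigma|\le|p|$. So every $\F$-valued function $c$ on the $j$-simplices of
$B\Sigma_\infty$ has a unique expansion
\[
 c=\sum_p\hat c(p)\,\nu_p ,
\]
in which only finitely many terms are non-zero on any one simplex. We say that
$c$ has \emph{finite degree} if only finitely many $\hat c(p)$ are non-zero.

\begin{lemma}\label{lem:degree}
The following hold.
\begin{enumerate}
 \item An $\F$-valued function of finitely many of the counts $\nu_p$ has finite
 degree.
 \item If $c$ has finite degree, then so does its composite with any face or
 degeneracy map.
 \item Let $c$ be a normalized $q$-cochain on $B\Sigma_\infty$, with $q\ge1$,
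 such that $\delta c$ has finite degree. Then $c-\delta e$ has finite degree for
 some normalized $(q-1)$-cochain $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
A function of finitely many bits is a polynomial in them, so for the first claim
we need only consider a product $\nu_p\nu_{p'}$. It counts pairs made of a copy
of $p$ and a copy of $p'$, and we group the pairs by their union. The union has
size at most $|p|+|p'|$. It is a pattern, since a common last point would also
be a common last point of the copy containing it. So $\nu_p\nu_{p'}$ is a finite
sum of pattern counts.

Let $\theta$ be a face or degeneracy map. It commutes with passing to a subset,
so
\[
 \nu_p\circ\theta=\sum_{p':\ \theta p'=p}\nu_{p'} .
\]
Every $p'$ in this sum has the same size as $p$, and is a pattern because $p$ is
one. This proves the second claim. It also shows that $c\mapsto\hat c$ commutes
with faces and degeneracies, if we set $\hat c=0$ on structures that are not
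patterns. Sorting the patterns by size, we get an isomorphism of normalized
cochain complexes
\[
 C^*(B\Sigma_\infty;\F)\;\cong\;\prod_{m\ge0}C^*(B\Sigma_m,B\Sigma_{m-1};\F),
\]
where $B\Sigma_{-1}$ is empty. A cochain has finite degree exactly when finitely
many of its components are non-zero.

For the third claim, let $c_m$ be the components of $c$. For all large $m$ we
have $\delta c_m=0$, and so $c_m=\delta e_m$ for some $e_m$ by
Fact~\ref{fact:nakaoka}. Let $e$ have these components for large $m$, and zero
components otherwise.
\end{proof}

Call a simplicial map $u\colon B\Sigma_\infty\to Z$ \emph{finitely determined}
if, for every $j$, its value on a $j$-simplex $\sigma$ depends only on the
counts $\nu_p(\sigma)$ for a fixed finite set of patterns $p$.

\begin{lemma}\label{lem:determined}
Let $Z$ be a Kan complex built from a point by finitely many principal
fibrations with fibres $K(\F,q)$, $q\ge1$, in their standard simplicial form.
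Then every map $B\Sigma_\infty\to Z$ is homotopic to a finitely determined map.
\end{lemma}

\begin{proof}
We use induction on the number of fibrations; for a point there is nothing to
prove. Let $Z\to Z'$ be the last fibration, classified by a normalized
$(q+1)$-cocycle $\kappa$ on $Z'$. In the standard form \cite{May}, a map to $Z$
is a pair $(u,c)$, where $u$ is a map to $Z'$ and $c$ is a normalized
$q$-cochain with $\delta c=u^*\kappa$. Changing $c$ by a coboundary gives a
homotopic map.

By induction and homotopy lifting, we may assume that $u$ is finitely
determined. Then $u^*\kappa$ has finite degree by part~1 of
Lemma~\ref{lem:degree}. By part~3, we may assume that $c$ has finite degree. The
value of $(u,c)$ on a $j$-simplex $\sigma$ is given by $u(\sigma)$ and the
values of $c$ on the $q$-dimensional faces of $\sigma$. By part~2, these depend
on finitely many counts.
\end{proof}

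\section{The lower bound}\label{sec:bound}

We identify $\{0,1\}^d$ with $[2^d]$ using the lexicographic order.

\begin{lemma}\label{lem:even}
Let $f_1,\dots,f_k$ be commuting permutations of $\{0,1\}^d$, computed by DATs
of height at most $r$. Let $\sigma$ be a $j$-simplex in the image of
$T^k\to B\Sigma_{2^d}$, with $j\le k$. If $p$ is a $j$-pattern of size $s\ge1$
and $skr+(k+1)s^2<d$, then $\nu_p(\sigma)=0$.
\end{lemma}

\begin{proof}
Write $f_I=\prod_{i\in I}f_i$. Then $\sigma=(f_{I_0},\dots,f_{I_j})$ for some
chain $\emptyset=I_0\subseteq\dots\subseteq I_j\subseteq[k]$. Number the points
of $p$. A structure has no non-trivial automorphism, so the copies of $p$ in
$\sigma$ correspond to the tuples $x=(x_1,\dots,x_s)$ of distinct strings that
are ordered as in $p$.

Fix an order of the DATs in $I_j$ that lists $I_1$ first, then
$I_2\setminus I_1$, and so on. Running them in this order on $x_u$ produces
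every $f_{I_a}(x_u)$. Let $U(x)$ be the set containing
\begin{itemize}
 \item every position read in these $s$ runs, and
 \item for each $a$ and each $u\ne u'$, the first position at which
 $f_{I_a}(x_u)$ and $f_{I_a}(x_{u'})$ differ.
\end{itemize}
Then $|U(x)|\le skr+(k+1)s^2<d$. Let $v$ be the first position outside $U(x)$,
and let $x'$ be obtained by flipping position $v$ in every $x_u$.

The runs on $x'$ reach the same leaves as the runs on $x$, and by
Lemma~\ref{lem:basic} they do not write position $v$. So each $f_{I_a}(x_u')$ is
$f_{I_a}(x_u)$ with position $v$ flipped. Any two of these strings first differ
at the same position as before. That position is not $v$, so the comparison has
the same outcome. Hence $x'$ is also a copy of $p$, and $U(x')=U(x)$. The map
$x\mapsto x'$ is thus an involution on the copies with no fixed point.
\end{proof}

\begin{thm}\label{thm:lower}
There is a constant $C$ with the following property. In every space-optimal code
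of dimension $d$ for at most three counters, of any lengths, some increment
reads at least $d/C-C$ bits in the worst case.
\end{thm}

\begin{proof}
Fix $k\le3$. Let $Z$ be the $k$-th Postnikov section of the $2$-localization of
$Q$. It is a simple space with finitely many non-zero homotopy groups, each of
them a finite $2$-group. It therefore has a model of the kind in
Lemma~\ref{lem:determined}. Choose a finitely determined map
$u\colon B\Sigma_\infty\to Z$ homotopic to the composite of $\beta$ with
$Q\to Z$. There is an integer $D\ge1$ such that, in dimensions up to $k$, the
map $u$ depends only on the counts of patterns of size at most $D$. Both $u$ and
$D$ are chosen before the code.

Suppose that a code has increments of height at most $r$, with
$Dkr+(k+1)D^2<d$. By Lemma~\ref{lem:even}, a simplex of dimension at most $k$ in
the image of $T^k$ has the same counts, up to size $D$, as the base point. So
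$u$ takes the same value on both. All simplices of $T^k$ above dimension $k$ are
degenerate, and hence the composite $T^k\to B\Sigma_\infty\to Z$ is constant.

On the other hand, $T^k$ has dimension $k$, so $[T^k,Z]$ is the $2$-localization
of the finite group $[T^k,Q]$. By Lemma~\ref{lem:class} our composite represents
$\eta^k\varepsilon_{[k]}$. This element has order two by Fact~\ref{fact:eta}, so
it remains non-zero after localization. The contradiction shows that
$r\ge(d-(k+1)D^2)/(kD)$.
\end{proof}

\chapter{Efficient generation for four or more counters}\label{ch:upper}

We split counter $i$ into a \emph{clock} $c_i$ of $O(\log n)$ bits, a long
\emph{body} $y_i$, and a \emph{head} $h_i$ of constant length. During one turn
of the clock we must do two things: add one to $h_i$ if $y_i$ consists entirely
of ones, and then add one to $y_i$. The second task is easy if we may borrow one
bit of $h_i$. The first task, the \emph{carry}, is where the obstruction lies.

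We carry out all $k$ carries jointly. The clocks specify a point on a
$k$-dimensional grid, and each step along a grid edge permutes the heads in a
way that depends on a few bits of the bodies. For the operations to commute, the
two routes around each square of the grid must agree. The next three sections
build such a table of permutations on a grid of polynomial size.

Until the proof of Theorem~\ref{thm:upper}, we fix $k\ge4$, and constants may
depend on $k$.

\section{An acyclic space for the carries}

Let $h=(h_1,\dots,h_k)$, where each $h_i$ is a number of $b$ bits and $b\ge2$ is
a constant. Let $\tau_i$ be the permutation that adds one to $h_i$ modulo $2^b$.
Let $z_i$ be the lowest bit of $h_i$; this is the bit that will be borrowed.

For $I\subseteq[k]$, let $W_I$ be the set of all bits of $h$ except the $z_j$
with $j\notin I$. Let $G_I$ be the alternating group of the set $\{0,1\}^{W_I}$.
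It acts on $h$ without reading or changing the other bits. Then
$G_J\subseteq G_I$ when $J\subseteq I$, and we put $G=G_{[k]}$. If $i\in I$ then
$\tau_i\in G_I$, since $\tau_i$ ignores at least one bit of $W_I$ and so is
even. The commuting permutations $\tau_i$ define a map $\lambda\colon T^k\to BG$
that takes $T^I$ into $BG_I$.

\begin{lemma}\label{lem:acyclic}
If $b$ is large enough, there are a simplicial set $A\supseteq T^k$ with
finitely many simplices in each dimension, subcomplexes $A_I$ for
$I\subseteq[k]$, and an extension $\lambda\colon A\to BG$, such that:
\begin{enumerate}
 \item $A_\emptyset$ is the base point, $A_{[k]}=A$, $T^I\subseteq A_I$, and
 $A_I\cap A_J=A_{I\cap J}$;
 \item each $A_I$ is acyclic;
 \item $\lambda(A_I)\subseteq BG_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|W_I|\ge k(b-1)$, Fact~\ref{fact:plus} lets us choose $b$ so that every
$BG_I^+$ is simply connected and every map $BG_I^+\to Q$ is injective on $\pi_j$
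for $j\le k$.

We build the $A_I$ in order of increasing $|I|$, starting with the base point.
Let $I$ be non-empty, and let $A_{<I}$ be the union of the $A_J$ with
$J\subsetneq I$. All intersections of these $A_J$ are acyclic, so $A_{<I}$ is
acyclic by repeated use of the Mayer--Vietoris sequence. Glue $T^I$ to $A_{<I}$
along its proper subtori, and call the result $U_I$. The map $\lambda$ is
already defined on $U_I$, with values in $BG_I$. We claim that the composite
$U_I\to BG_I\to BG_I^+$ is null-homotopic.

Its restriction to $A_{<I}$ is null-homotopic by obstruction theory, because
$A_{<I}$ is acyclic and $BG_I^+$ is simply connected. So up to homotopy it
factors through $U_I/A_{<I}=S^{|I|}$, by some element
$o\in\pi_{|I|}(BG_I^+)$. Let $\bar o\in\pi^s_{|I|}$ be the image of $o$.
Restricting to $T^I$, we see that the class of $T^I\to BG_I\to Q$ is
$\pm\bar o\,\varepsilon_I$. By Lemma~\ref{lem:class}, this class is also
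\[
 2^{(k-|I|)(b-1)}\,\eta^{|I|}\,\varepsilon_I .
\]
For $I\ne[k]$ this vanishes because $2\eta=0$. For $I=[k]$ it vanishes because
$\eta^k=0$. This is where we need $k\ge4$. Thus $\bar o=0$, so $o=0$, which
proves the claim.

By the claim, $U_I\to BG_I$ lifts up to homotopy to the homotopy fibre $F_I$ of
$BG_I\to BG_I^+$, which is acyclic. The space $BG_I^+$ is simply connected and
has finite reduced homology groups. Its homotopy groups are therefore finite, by
Serre's theorem, and so are those of $F_I$. Take $F_I$ to be a minimal Kan
complex. It then has finitely many simplices in each dimension, since at most
$|\pi_j(F_I)|$ of its $j$-simplices can share a boundary.

As $F_I$ and $BG_I$ are Kan complexes, we may take the lift, the map
$F_I\to BG_I$, and the homotopy to be simplicial. Let $A_I$ be the mapping
cylinder of the lift $U_I\to F_I$. It contains $U_I$ and is equivalent to $F_I$,
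so it is acyclic. The homotopy and the map $F_I\to BG_I$ extend $\lambda$ over
it. The simplices added for different sets $I$ are distinct, which gives
$A_I\cap A_J=A_{I\cap J}$.
\end{proof}

We fix $b$, $A$ and $\lambda$ from now on. None of them depends on the lengths
of the counters.

\section{Keeping the trees shallow}

Abbreviate $E(S,A_I)$ to $E(S,I)$, and $Y^r(S,A_I)$ to $Y^r(S,I)$. If
$S\subseteq V$, we regard $E(S,I)$ as the subcomplex of $E(V,[k])$ whose
simplices ignore the variables outside $S$ and take their values in $A_I$.

Each simplex $\sigma$ of $E(V,[k])$ has a smallest pair $(S,I)$ with
$\sigma\in E(S,I)$, which we call its \emph{carrier}. Indeed, $S$ is the set of
variables on which $\sigma$ depends, and a smallest $I$ exists because
$A_I\cap A_J=A_{I\cap J}$. The carrier of a face of $\sigma$ is contained in the
carrier of $\sigma$.

The next lemma halves the height of our trees, at the price of a constant number
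of subdivisions.

\begin{lemma}\label{lem:halve}
There is a constant $t$ with the following property. For every $V$, the
inclusion of the $k$-skeleton of $Y^{2k}(V,[k])$ into $\Ex^\infty E(V,[k])$ is
homotopic to a map $\rho$ with values in $\Ex^tY^k(V,[k])$. Moreover, on a
simplex $\sigma\in E(S,I)$, the homotopy stays in $\Ex^\infty E(S,I)$ and
$\rho(\sigma)$ lies in $\Ex^tY^k(S,I)$.
\end{lemma}

\begin{proof}
We define the homotopy on the non-degenerate simplices, by induction on their
dimension $j\le k$. Let $\sigma$ have carrier $(S,I)$. On the boundary of
$\sigma$, the homotopy is already defined, stays in $\Ex^\infty E(S,I)$, and
ends in $\Ex^\infty Y^k(S,I)$. These two spaces are Kan complexes, and they form
a $k$-connected pair by Theorem~\ref{thm:connected}. Since $j\le k$, the
homotopy extends over $\Delta^j\times\Delta^1$ within the first space and ends
in the second.

It remains to choose $t$ independently of $V$. A tree of height $2k$ involves
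fewer than $4^k$ variables, and $A$ has finitely many simplices of dimension at
most $k$. So, over all $V$, there are only finitely many simplices $\sigma$ up
to an order-preserving renaming of the variables in $S$. We choose the extension
once for each of these classes, and transport it by renaming. This is consistent
with the choices in lower dimensions, because renaming $\sigma$ also renames its
faces. We have made finitely many choices of $\rho(\sigma)$, and all of them lie
in a single finite stage $\Ex^t$.
\end{proof}

\section{The carry table}

The \emph{grid} of side $M$ has the vertex set $(\Z/M)^k$. It has an edge from
$g$ to $g+e_i$ for every vertex $g$ and every unit vector $e_i$.

\begin{lemma}\label{lem:table}
There is a constant $a$ such that the following holds. Let $n\ge2$, let
$1\le m_1,\dots,m_k\le n$, and let $M\ge n^a$. Then we can assign a permutation
$\lambda_e(y)\in G$ to each grid edge $e$ and each $y=(y_1,\dots,y_k)$, with
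$y_i\in\{0,1\}^{m_i}$, so that:
\begin{enumerate}
 \item for each $e$, the permutation $\lambda_e(y)$ can be found by reading at
 most $k$ bits of $y$;
 \item for each $y$, the two routes across any square of the grid have the same
 product;
 \item if both ends of $e$ have $j$-th coordinate $0$, then $\lambda_e(y)$ does
 not depend on $y_j$, and it neither reads nor changes $z_j$;
 \item the product along the $i$-th axis, from the origin back to the origin, is
 $\tau_i$ if $y_i$ consists entirely of ones, and is the identity otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We first solve the problem on a subdivided torus, and then pass to the grid.

\textbf{The subdivided torus.}
Triangulate $\R/\Z$ with the ordered vertices $0<1/3<2/3$. The $k$-fold product
is an ordered simplicial complex $K$ that triangulates $(\R/\Z)^k$. Let $K^I$ be
the subcomplex on which the coordinates outside $I$ are $0$. Sending the edge
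$[0,1/3]$ around the circle, and the other two edges to the base point, gives a
simplicial map $K\to T^k$ that takes $K^I$ into $T^I$.

Let $V_\ell=[k]\times[2^\ell]$, ordered lexicographically, and let
$V_\ell^I=I\times[2^\ell]$. We construct simplicial maps
$\varphi_\ell\colon\sd^{t\ell}K\to Y^k(V_\ell,[k])$ with two properties.
\begin{itemize}
 \item[(i)] The subdivision of $K^I$ is sent into $Y^k(V_\ell^I,I)$.
 \item[(ii)] Evaluate $\varphi_\ell$ at an assignment $x$, giving a map to $A$.
 Then the circle $K^{\{i\}}$ is sent to the class of $T^{\{i\}}$ in $\pi_1(A)$
 if $x$ is $1$ on all of $V_\ell^{\{i\}}$, and to the trivial class otherwise.
\end{itemize}
For $\ell=0$ there is one variable $x_i$ for each counter. At the assignment
$x$, let $\varphi_0$ be the map $K\to T^k$, followed by the projection that
collapses each coordinate $i$ with $x_i=0$, followed by $T^k\subseteq A$. Any
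function of $k$ variables has an ordered tree of height $k$, and both properties
hold.

Given $\varphi_\ell$, replace each variable $(i,v)$ by the conjunction of the
variables $(i,2v-1)$ and $(i,2v)$ of $V_{\ell+1}$. The trees remain ordered and
their heights at most double. The domain has dimension $k$, so we now have a map
into the $k$-skeleton of $Y^{2k}(V_{\ell+1},[k])$. Compose it with $\rho$ from
Lemma~\ref{lem:halve}, and let $\varphi_{\ell+1}$ be the adjoint of the
composite. Property (i) is preserved because $\rho$ respects carriers. The
homotopy in Lemma~\ref{lem:halve} fixes the base point, since
$E(\emptyset,\emptyset)$ is a single point. So property (ii) is preserved, by
Fact~\ref{fact:ex}.

Take $\ell=\lceil\log n\rceil$ and $K'=\sd^{t\ell}K$. Set the variable $(i,v)$
to bit $v$ of $y_i$ if $v\le m_i$, and to $1$ otherwise. For each $y$,
evaluating $\varphi_\ell$ and applying $\lambda$ gives a map $K'\to BG$. The
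label of any one edge of $K'$ is computed from $y$ by a tree of height at most
$k$. We give a reversed edge the inverse label.

\textbf{Passing to the grid.}
Give $(\R/\Z)^k$ the maximum metric. The barycentric coordinates of $K$ are
Lipschitz functions, with some constant $\Lambda_0$. If a complex of dimension
$k$ has barycentric coordinates $\xi_v$, then in its subdivision the coordinate
belonging to a simplex $\sigma$ is
\[
 |\sigma|\cdot\max\Bigl(0,\ \min_{v\in\sigma}\xi_v-\max_{v\notin\sigma}\xi_v\Bigr),
\]
where $|\sigma|\le k+1$ is the number of vertices of $\sigma$. So the
coordinates of $K'$ have Lipschitz constant at most
$\Lambda=\Lambda_0(2k+2)^{t\ell}$. This is polynomial in $n$, and we choose $a$
so that $n^a>(k+1)\Lambda$ for all $n\ge2$.

Place the grid vertex $g$ at the point $g/M$. Choose a vertex $w(g)$ of $K'$
whose coordinate at this point is at least $1/(k+1)$. That coordinate stays
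positive within distance $1/M$ of the point. Vertices whose coordinates are
positive at a common point span a simplex. Therefore the images under $w$ of the
ends of a grid edge, or of the four corners of a grid square, span a simplex of
$K'$.

For the edge $e$ from $g$ to $g'$, define $\lambda_e(y)$ to be the label of the
edge of $K'$ from $w(g)$ to $w(g')$, or the identity if $w(g)=w(g')$. Part~1 is
immediate. Part~2 holds because both routes stay inside one simplex of $K'$.

If $e$ lies in $K^I$, then $w(g)$ and $w(g')$ are vertices of the smallest
simplex containing $g/M$, and this simplex lies in $K^I$. Taking
$I=[k]\setminus\{j\}$, part~3 follows from (i) and $\lambda(A_I)\subseteq BG_I$.

Finally, $w(0)=0$. For each point of a grid edge from $g$ to $g'$, the smallest
simplex containing that point has both $w(g)$ and $w(g')$ as vertices. A
straight-line homotopy, fixing the origin, thus takes the $i$-th axis to its
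image path in $K'$. Part~4 follows from (ii), since $\lambda$ labels the circle
$T^{\{i\}}$ by $\tau_i$.
\end{proof}

\section{TorusIncrement}\label{sec:torusincrement}

We still need a way to increment the bodies. A \emph{gate} flips one bit if a
given set of at most two other bits are all $1$. The following lemma uses the
borrowed-bit method of Barenco \textit{et al.} \cite{Barenco}, and we include
the short proof.

\begin{lemma}\label{lem:gates}
Let $y$ be a number of $m$ bits and let $z$ be one further bit. There is a
sequence of $O(m^3)$ gates on $(y,z)$ that adds one to $y$ modulo $2^m$ and
restores $z$, whatever its initial value.
\end{lemma}

\begin{proof}
Let $\Flip(x;S)$ flip the bit $x$ when all bits of $S$ are $1$. Suppose that
$s=|S|\ge3$, and that $z$ is a spare bit outside $S\cup\{x\}$. Split $S$ into
$S_1$ and $S_2$, with $|S_1|=\lceil s/2\rceil$. The sequence
\[
 \Flip(z;S_1),\quad\Flip(x;S_2\cup\{z\}),\quad
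 \Flip(z;S_1),\quad\Flip(x;S_2\cup\{z\})
\]
performs $\Flip(x;S)$ and restores $z$. Each of the four operations has at most
$\lfloor s/2\rfloor+1<s$ control bits, and each has a spare bit of its own,
namely $x$ or a bit of $S_1$. The recursion has depth $\log s+O(1)$, and so uses
$O(s^2)$ gates. To increment $y$, take its bits from the highest to the lowest,
and flip each one if all lower bits are $1$.
\end{proof}

Let $n$ be an upper bound on the lengths of the counters. Choose a power of two
$M=n^{O(1)}$ that is at least $n^a$, and at least the number of gates in
Lemma~\ref{lem:gates} for every $m\le n$. Counter $i$ contributes three fields
to the string:
\begin{itemize}
 \item a clock $c_i\in\Z/2M$, stored as a BRGC of $\log(2M)$ bits;
 \item a head $h_i$ of $b$ bits;
 \item a body $y_i$ of $m_i=d_i-\log(2M)-b$ bits, where we require $m_i\ge1$.
\end{itemize}
Apply Lemma~\ref{lem:gates} to $(y_i,z_i)$, and pad the sequence with identity
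operations to obtain $\gamma_{i,0},\dots,\gamma_{i,M-1}$. The clocks determine a
grid vertex $g(c)$, whose $j$-th coordinate is $c_j$ if $0\le c_j<M$ and is $0$
otherwise.

\begin{algorithm}[H]
 \caption{TorusIncrement}
 \KwIn{$i$: the counter to increment; $c$, $h$, $y$: the clocks, heads and
 bodies}
 read all the clocks\;
 \eIf{$c_i<M$}{
  let $e$ be the grid edge from $g(c)$ to $g(c)+e_i$\;
  $h\leftarrow\lambda_e(y)(h)$ \tcp*[l]{a carry step}
 }{
  apply $\gamma_{i,\,c_i-M}$ to $(y_i,z_i)$ \tcp*[l]{a body step}
 }
 $c_i\leftarrow c_i+1 \bmod 2M$\;
\end{algorithm}

\begin{lemma}\label{lem:correct}
Let $f_i$ be the map computed by \texttt{TorusIncrement} for counter $i$. Then
$f_1,\dots,f_k$ are the increments of a space-optimal code for counters of
lengths $d_1,\dots,d_k$.
\end{lemma}

\begin{proof}
Each $f_i$ is a permutation. To invert it, move the clock back, and then undo
either the gate or the permutation $\lambda_e(y)$. In the second case $y$ has
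not changed, so $\lambda_e(y)$ can be found again.

Next we check that $f_i$ and $f_j$ commute for $i\ne j$. Neither changes the
other's clock, so the kind of step taken by each does not depend on the order. A
carry step for counter $i$ moves $g(c)$ by $e_i$, and a body step does not move
it.

\textbf{Case of two body steps:} The two gates act on disjoint sets of bits.

\textbf{Case of two carry steps:} Neither changes $y$. The two orders follow the
two routes across a grid square, and these agree by part~2 of
Lemma~\ref{lem:table}.

\textbf{Case of a carry step for $i$ and a body step for $j$:} The $j$-th
coordinate of $g(c)$ is $0$ throughout, and both orders use the same edge $e$.
By part~3 of Lemma~\ref{lem:table}, the carry step neither depends on nor
changes $y_j$ and $z_j$. The gate involves no other bits.

Now apply $f_i$ exactly $2M$ times to a string whose clocks are all zero. By
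part~4 of Lemma~\ref{lem:table}, the first $M$ steps add one to $h_i$ if $y_i$
is all ones, and otherwise leave $h$ as it was. The last $M$ steps add one to
$y_i$. So on these strings, $f_i^{2M}$ adds one to the number $2^{m_i}h_i+y_i$
modulo $2^{m_i+b}$, and changes nothing else.

Since $2M\cdot2^{m_i+b}=2^{d_i}$, the map
\[
 \Enc(v_1,\dots,v_k)=f_1^{v_1}\cdots f_k^{v_k}(00\dots0)
\]
is well defined on $\prod_i\Z/2^{d_i}$. Its image contains every string whose
clocks are zero. Any other string can be moved to one of these by powers of the
$f_i$, so $\Enc$ is onto. Both sets have $2^d$ elements, and hence $\Enc$ is a
bijection.
\end{proof}

\begin{thm}\label{thm:upper}
There is an absolute constant $C$ with the following property. Let $k\ge4$ and
$n\ge2$, and let $C\log n\le d_i\le n$ for every $i$. Then there is a
space-optimal code for counters of lengths $d_1,\dots,d_k$ in which every
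increment and every decrement is performed by a DAT that reads at most
$C\log n$ bits and writes at most $C$ bits.
\end{thm}

\begin{proof}
Divide the counters into groups of between four and seven, and store the groups
separately. We may therefore assume that $4\le k\le7$, so that all constants are
absolute. We have $\log M=O(\log n)$, and so every $m_i\ge1$ if $C$ is large
enough. By Lemma~\ref{lem:correct}, \texttt{TorusIncrement} generates a
space-optimal code.

The algorithm reads $k\log(2M)$ clock bits. A carry step then reads at most $k$
bits of $y$ and the $kb$ bits of $h$, while a body step reads at most three
bits. The algorithm writes one clock bit and at most $kb$ other bits. The
inverse operation, described in the proof of Lemma~\ref{lem:correct}, has the
same costs.
\end{proof}

\begin{corollary}\label{cor:main}
We have $R_k(n)=\Theta(n)$ for $k\le3$, and $R_k(n)=\Theta(\log n)$ for
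$k\ge4$.
\end{corollary}

\begin{proof}
Standard binary notation gives $R_k(n)\le n$. The other bounds are
Theorem~\ref{thm:lower}, Theorem~\ref{thm:upper} and Lemma~\ref{lem:basic}.
\end{proof}

\begin{corollary}
For large $n$, a counter of length $n$ and three counters of length $O(\log n)$
have a space-optimal quasi-Gray code with $O(\log n)$ reads. If the three
companions are replaced by at most two, of any lengths, then some increment
needs $\Omega(n)$ reads.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:upper} with three lengths equal to
$\lceil C\log n\rceil$, and then apply Theorem~\ref{thm:lower}.
\end{proof}

\begin{corollary}
Suppose that memory is probed in cells of $\Theta(\log n)$ bits. With no
redundant bits, at most three counters of length $n$ need $\Omega(n/\log n)$
probes for some increment, while four or more need only $O(1)$ probes for each
operation.
\end{corollary}

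\begin{proof}
A probe reads $O(\log n)$ bits, so Theorem~\ref{thm:lower} gives the first
claim. For the second, store the clocks and heads of each group consecutively.
They occupy $O(1)$ cells, and an operation touches at most seven other bits.
\end{proof}

\chapter{Conclusion}\label{ch:conclusion}

\section{Summary}

We have determined, up to constant factors, how many bits must be read to update
any number of equal-length binary counters stored without redundancy. The parity
obstruction for one counter is the first of three, which are $\eta$, $\eta^2$
and $\eta^3$. Each of them forces a linear number of reads. There is no fourth,
and four counters can be maintained with logarithmic reads, constant writes and
space efficiency exactly $1$. By Lemma~\ref{lem:gray}, this is possible for
quasi-Gray codes but not for Gray codes.

\section{Future work}

Our algorithm depends on a finite table, given by Lemmas~\ref{lem:acyclic}
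and~\ref{lem:halve}, which we have shown to exist but have not written down. Is
there a small explicit one? Can the number of bits written be brought down to
two?

For two and three counters, what is the right constant in the linear bound?
What happens when at most three counters are long, and there are further
counters much shorter than $\log n$?

The same question can be asked of any group of order $2^d$ with given
generators, where each operation multiplies the stored element by a generator.
For which such groups is a class in stable cohomotopy the only obstacle to
logarithmic reads?

\begin{thebibliography}{99}

\bibitem{Adams} J.~F. Adams. \emph{Infinite Loop Spaces}. Annals of Mathematics
Studies 90, Princeton University Press, 1978.

\bibitem{Amarilli} A.~Amarilli, C.~David, N.~Francis, V.~Marsault, M.~Monet and
Y.~Strozecki. Gray codes with constant delay and constant auxiliary space.
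\emph{ICALP 2026}. arXiv:2602.11791.

\bibitem{Barenco} A.~Barenco et al. Elementary gates for quantum computation.
\emph{Physical Review A} 52 (1995), 3457--3467.

\bibitem{BP} M.~Barratt and S.~Priddy. On the homology of non-connected monoids
and their associated groups. \emph{Comment. Math. Helv.} 47 (1972), 1--14.

\bibitem{Barrington} D.~A. Barrington. Bounded-width polynomial-size branching
programs recognize exactly those languages in $NC^1$. \emph{J. Comput. System
Sci.} 38 (1989), 150--164.

\bibitem{Bose} P.~Bose, P.~Carmi, D.~Jansens, A.~Maheshwari, P.~Morin and
M.~Smid. Improved methods for generating quasi-Gray codes. \emph{SWAT 2010},
224--235.

\bibitem{BGPS} G.~S. Brodal, M.~Greve, V.~Pandey and S.~R. Satti. Integer
representations towards efficient counting in the bit probe model.
\emph{J. Discrete Algorithms} 26 (2014), 34--44.

\bibitem{CDKS} D.~Chakraborty, D.~Das, M.~Kouck\'y and N.~Saurabh. Space-optimal
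quasi-Gray codes with logarithmic read complexity. \emph{ESA 2018},
12:1--12:15.

\bibitem{Dold} A.~Dold. Decomposition theorems for $S(n)$-complexes.
\emph{Ann. of Math.} 75 (1962), 8--16.

\bibitem{FMS} G.~S. Frandsen, P.~B. Miltersen and S.~Skyum. Dynamic word
problems. \emph{J. ACM} 44 (1997), 257--271.

\bibitem{Fredman} M.~L. Fredman. Observations on the complexity of generating
quasi-Gray codes. \emph{SIAM J. Comput.} 7 (1978), 134--146.

\bibitem{GJ} P.~G. Goerss and J.~F. Jardine. \emph{Simplicial Homotopy Theory}.
Birkh\"auser, 1999.

\bibitem{Gray} F.~Gray. Pulse code communication. U.S. Patent 2,632,058, 1953.

\bibitem{Hatcher} A.~Hatcher. \emph{Algebraic Topology}. Cambridge University
Press, 2002.

\bibitem{Hausmann} J.-C. Hausmann. Manifolds with a given homology and
fundamental group. \emph{Comment. Math. Helv.} 53 (1978), 113--134.

\bibitem{HH} J.-C. Hausmann and D.~Husemoller. Acyclic maps.
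\emph{Enseign. Math.} 25 (1979), 53--75.

\bibitem{Jansens} D.~Jansens. \emph{Improved Methods For Generating Quasi-Gray
Codes}. Master's thesis, Carleton University, 2010. arXiv:1010.0905.

\bibitem{JiYang} M.~Ji and B.~Yang. $K$-theoretic obstructions to linearizing
QCA representations. arXiv:2606.19657, 2026. See also arXiv:2602.16572.

\bibitem{Kan} D.~M. Kan. On c.s.s.\ complexes. \emph{Amer. J. Math.} 79 (1957),
449--476.

\bibitem{May} J.~P. May. \emph{Simplicial Objects in Algebraic Topology}.
Van Nostrand, 1967.

\bibitem{Nakaoka} M.~Nakaoka. Decomposition theorem for homology groups of
symmetric groups. \emph{Ann. of Math.} 71 (1960), 16--42.

\bibitem{Palmer} M.~Palmer. Homological stability for oriented configuration
spaces. \emph{Trans. Amer. Math. Soc.} 365 (2013), 3675--3711.
arXiv:1106.4540.

\bibitem{RM} M.~Z. Rahman and J.~I. Munro. Integer representation and counting
in the bit probe model. \emph{Algorithmica} 56 (2010), 105--127.

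\bibitem{Raskin} M.~Raskin. A linear lower bound for incrementing a
space-optimal integer representation in the bit-probe model. \emph{ICALP 2017}.
arXiv:1607.00242.

\bibitem{Segal} G.~Segal. Categories and cohomology theories. \emph{Topology} 13
(1974), 293--312.

\bibitem{Toda} H.~Toda. \emph{Composition Methods in Homotopy Groups of
Spheres}. Annals of Mathematics Studies 49, Princeton University Press, 1962.

\end{thebibliography}
\end{document}
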